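\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\W}{\mathcal W}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\hyp}[1]{\textup{\textbf{(H#1)}}}

\title{Exponential mixing of infinite-dimensional\\ Piecewise Deterministic Markov Processes.\\ Application to randomly switched Navier--Stokes equations.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study semilinear parabolic equations whose vector field is switched among finitely many choices, at rates that may depend on the state. Under H\"ormander's bracket condition we prove that the resulting Piecewise Deterministic Markov Process (PDMP) has finitely many ergodic measures, and that it is exponentially mixing if and only if it has an accessible point. This holds for all large switching rates, and for every positive rate if the linear part has wide spectral gaps. No contraction property is assumed. As a consequence, for any viscosity, the two-dimensional Navier--Stokes equations are exponentially mixing when the force switches fast enough among five fixed fields. With dissipation $(-\Delta)^\sigma$, $\sigma\ge 3/2$, every switching rate is allowed.
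\end{abstract}

\noindent{\small\textbf{Keywords:} infinite-dimensional PDMPs, random switching, control randomization, H\"ormander condition, exponential mixing, Navier--Stokes equations.}

\medskip
\noindent{\small\textbf{MSC 2020:} 60J25, 37A25, 37L40, 35Q30, 93B07.}

\section{Introduction}

In this paper we study the long time behavior of a parabolic equation on a Hilbert space whose vector field is switched at random times among finitely many choices. The solution, together with the current choice, is an infinite-dimensional Piecewise Deterministic Markov Process (PDMP). We prove that H\"ormander's bracket condition and the existence of an accessible point imply exponential mixing, provided that either the switching is fast or the linear part has wide spectral gaps. We apply this result to the Navier--Stokes equations.

In finite dimension, bracket conditions and accessibility give unique ergodicity and exponential convergence, by the theorems of Bakhtin and Hurth \cite{BH} and of Bena\"im, Le Borgne, Malrieu and Zitt \cite{BLMZ}. See \cite{NR} for degenerate Poisson kicks and Galerkin approximations of PDEs. To our knowledge, the corresponding question for the PDEs themselves has remained open. The results available in infinite dimension are of three kinds.
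\begin{itemize}
\item The flows contract on average, as in \cite{CH}, \cite{LMR}.
\item The noise acts directly on all the determining modes, as in \cite{KS}, \cite{Ne}.
\item The noise acts on a few modes, but it has infinitely many degrees of freedom in each time interval. This is the case for white noise \cite{HM}, \cite{HM2}, for the bounded noises of \cite{KNS}, and for the subordinated Brownian motions of \cite{PZZ}.
\end{itemize}
The third group relies on the fact that the derivative of the solution with respect to the noise has dense range. For a switched equation this derivative has finite rank, since the only continuous random parameters are the jump times.

Our construction of the process comes from control randomization, developed by Kharroubi and Pham \cite{KP} and extended to Hilbert space-valued PDMPs by Bandini and Thieullen \cite{BT}. In that method the control is replaced by the current mark of a Poisson random measure, and decisions become changes of intensity. All the laws involved then have densities with respect to one reference law. In \cite{KP}, \cite{BT} the aim is to represent a value function. We use the reference law to handle state-dependent rates, by viewing a switched equation, whatever its rates, as the randomization of a control system. A prescribed control is then approximately reproduced with positive probability. Moreover, a small displacement of its jump times, even an anticipating one, costs only a small change of density.

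Two further ingredients are needed. First, we construct a finite switching pattern which detects any given number of modes of the adjoint state, at every small time scale. If the switching is fast, the pattern occurs often. If it is slow, the pattern is rare, and its effect could be destroyed by the instability of the equation before it occurs again. The second ingredient deals with this: under a spectral gap condition, a single occurrence suffices to turn a perturbation into one that decays at all later times. The waiting time is then paid for by working with H\"older rather than Lipschitz observables.

Several tools come from earlier work. Differentiation with respect to jump times goes back to \cite{CP} and is central in \cite{BH}, \cite{BLMZ}. The regularized control, and the passage from a smoothing inequality to ergodicity, follow \cite{HM}, \cite{HM2}. Transformations of the noise close to the identity are used in \cite{Sh}, \cite{KNS}, and the use of an irregular control to separate brackets is inspired by \cite{KNS}. Lemma \ref{L:gap} is a form of the cone condition of inertial manifold theory \cite{FST}, \cite{MS}.

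Some questions are left open. For the Navier--Stokes equations with ordinary dissipation, our threshold on the rate depends on the viscosity and is not explicit, and we do not treat slower switching. Also, we require the bracket condition on a whole invariant set, whereas one accessible point is enough in finite dimension.

Section \ref{S:control} introduces the control system and its observability properties. In Section \ref{S:rand} we randomize the control and construct the PDMP. Section \ref{S:main} contains the main result, Theorem \ref{T:main}, which is applied to fluid equations in Section \ref{S:NS}. The proofs are collected in Sections \ref{S:proofs1} and \ref{S:proofs2}.

\section{The underlying control system}\label{S:control}

Let $E$ be an infinite-dimensional real separable Hilbert space, with norm $\|\cdot\|$ and inner product $\langle\cdot,\cdot\rangle$. Let $A$ be a finite set. We consider the vector fields $F_a(x)=-Lx+b_a(x)$, $a\in A$. A \emph{control} is a right-continuous map $\alpha:[0,\infty)\to A$ with finitely many jumps in bounded intervals. We denote by $\phi^\alpha(t,x)$ the mild solution of
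\begin{equation}\label{state}
\dot x(t)=F_{\alpha(t)}(x(t)),\qquad x(0)=x .
\end{equation}

\noindent\hyp{L} $L$ is self-adjoint with compact resolvent, and its eigenvalues are $0<\lambda_1\le\lambda_2\le\cdots$.

\medskip
We write $E_s$, $s\in\R$, for the scale of spaces with norms $\|x\|_s=\|L^sx\|$, and $\Pi_N$ for the orthogonal projection on the first $N$ eigenvectors.

\medskip
\noindent\hyp{b}

\noindent (i) There is $\theta\in[0,1/2]$ such that, for all $a\in A$ and $s\ge0$, the map $b_a:E_s\to E_{s-\theta}$ is of class $C^\infty$. The map and each of its derivatives are bounded on bounded sets.

\noindent (ii) There is a nonempty closed set $K\subset E$, bounded in every $E_s$, such that for all $x\in K$ and all controls $\alpha$ the solution is global and $\phi^\alpha(t,x)\in K$ for $t\ge0$.

\medskip
The set $K$ is compact, and all the norms $\|\cdot\|_s$ induce the same topology on it. Trajectories in $K$ are piecewise $C^1$ in every $E_s$, with uniformly bounded speed. Let $R(x)$ be the closure of the set of all points $\phi^\alpha(t,x)$. A point is called \emph{accessible} if it belongs to $R(x)$ for every $x\in K$.

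A \emph{word} of length $|w|=j\ge0$ is a sequence $w=(a,a';c_1,\dots,c_j)$ of elements of $A$ with $a\ne a'$. We write $wc$ for the word obtained by appending $c\in A$, and define
\[
G_{(a,a')}=F_a-F_{a'},\qquad G_{wc}=[F_c,G_w]=DG_w\,F_c-DF_c\,G_w .
\]
By \hyp{b}, each $G_w$ is smooth from $E_{s+r}$ to $E_s$ for all $s\geq0$ and some $r=r(w)$. In particular it is continuous from $K$ to every $E_s$.

\medskip
\noindent\hyp{Lie} For every $x\in K$, the vectors $G_w(x)$ span a dense subspace of $E$.

\medskip
The three hypotheses above are in force throughout Sections \ref{S:control}--\ref{S:main}. The next one is assumed only when explicitly mentioned.

\medskip
\noindent\hyp{gap} $\displaystyle\limsup_{N\to\infty}\,(\lambda_{N+1}-\lambda_N)\,\lambda_{N+1}^{-\theta}=\infty$.

\subsection{The linearized equation}

Given a trajectory $x(t)=\phi^\alpha(t,x)$ in $K$, set $\Gamma(t)=Db_{\alpha(t)}(x(t))$. Let $J_{s,t}$, $s\le t$, be the evolution operator of $\dot z=-Lz+\Gamma(t)z$.

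\begin{lemma}\label{L:lin}
There are constants $c_0$, $C$ and $C_T$, independent of the initial points in $K$ and of the controls, such that the following hold for $0\le s<t\le T$.
\begin{itemize}
\item[(i)] $\|J_{s,t}z\|\le e^{c_0(t-s)}\|z\|$ and $\|J_{s,t}z\|\le C_T(t-s)^{-1/2}\|z\|_{-1/2}$.
\item[(ii)] $\|\phi^{\alpha'}(t,y)-\phi^\alpha(t,x)\|\le e^{c_0t}\big(\|y-x\|+C\,\mathrm{Leb}\{r\le t:\alpha(r)\ne\alpha'(r)\}\big)$.
\item[(iii)] For every word $w$, the map $t\mapsto J_{t,T}G_w(x(t))$ is Lipschitz continuous, and its derivative is $J_{t,T}G_{w\alpha(t)}(x(t))$ almost everywhere.
\end{itemize}
\end{lemma}
\noindent The proof is given in Section \ref{P:lin}.

\subsection{Observability of the adjoint state}

For $\psi\in E$ we call $p(t)=J_{t,T}^*\psi$ the adjoint state.

\begin{definition}
A \emph{pattern} consists of marks $a_0,\dots,a_M\in A$ with $a_{j-1}\ne a_j$, times $0<t_0<\dots<t_M<1$, and a number $\rho>0$ such that the points $0,t_0,\dots,t_M,1$ are more than $4\rho$ apart. A control \emph{follows} the pattern on $[t,t+\eta]$ if there are times $\tau_j=t+\eta s_j$, with $|s_j-t_j|<\rho$, such that it is constant on $[t,\tau_0)$ and equal to $a_j$ on $[\tau_j,\tau_{j+1})$ for $0\le j\le M$. Here $\tau_{M+1}=t+\eta$.
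\end{definition}

\begin{proposition}\label{P:obs}
For every $N$ there exist a pattern and $\eta_0\in(0,1]$ with the following property. For each $\eta\in(0,\eta_0]$ there is $C_\eta$ such that, whenever $x\in K$, $\psi\in E$ and $\alpha$ follows the pattern on $[t,t+\eta]\subset[0,T]$,
\begin{equation}\label{obs}
\|\Pi_Np(t+\eta)\|\le\tfrac12\|p(t+\eta)\|+C_\eta\sum_{j=1}^M\big|\langle p(\tau_j),G_{(a_{j-1},a_j)}(x(\tau_j))\rangle\big| .
\end{equation}
\end{proposition}
\noindent The proof is given in Section \ref{P:obsproof}. It matters that the pattern does not depend on $\eta$.

\begin{lemma}\label{L:gap}
Under \hyp{gap} there exist $N$ and $\ell>0$ such that, for all trajectories in $K$, all $\psi\in E$ and all $0\le t\le T$,
\begin{equation}\label{cone}
\|p(t)\|\le\sqrt2\,\|\Pi_Np(t)\|+e^{-\ell(T-t)}\|\psi\| .
\end{equation}
\end{lemma}
\noindent The proof is given in Section \ref{P:gap}.

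\section{Control randomization}\label{S:rand}

\subsection{Construction of the PDMP}

The process jumps from $(x,a)$ to $(x,c)$ at rate $\Lambda\nu(x,a,c)$, where $\Lambda>0$ and $\nu$ satisfies the following standing hypothesis.

\medskip
\noindent\hyp{$\nu$} The function $\nu:K\times A\times A\to[\nu_-,\nu_+]\subset(0,\infty)$ is Lipschitz continuous in $x$ for the norm of $E$.

\medskip
We construct it from a reference law, as in \cite[Section 3]{BT}. Let $\Omega$ be the space of locally finite configurations $\omega=(T_j,A_j)_{j\geq1}$ in $(0,\infty)\times A$ with increasing times. Let $\P$ be the Poisson law on $\Omega$ whose intensity is $\Lambda\,dt$ times the counting measure. Given $(x,a)\in K\times A$, set $I_t=a$ for $t<T_1$, set $I_t=A_j$ on $[T_j,T_{j+1})$, and let $X_t=\phi^I(t,x)$. The process
\begin{equation}\label{Z}
Z_t=\exp\Big(\Lambda\int_0^t\sum_{c\in A}\big(1-\nu(X_s,I_s,c)\big)ds\Big)\prod_{T_j\le t}\nu(X_{T_j},I_{T_j-},A_j)
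\end{equation}
is a positive $\P$-martingale. Let $\P^{x,a}$ be the law with density $Z_t$ on the events up to time $t$. By the Girsanov theorem for point processes \cite{J}, under $\P^{x,a}$ points with mark $c$ arrive with intensity $\Lambda\nu(X_t,I_{t-},c)$. Thus $(X,I)$ is the required PDMP, and its semigroup is
\[
P_tf(x,a)=\E\big[Z_tf(X_t,I_t)\big],
\]
where $\E$ always denotes expectation under $\P$.

\subsection{Displacement of the jump times}

Fix a pattern, $\eta\in(0,1]$, an integer $n$, and $T\ge n\eta+1$. Let $\W(\omega)$ be the set of $k\in\{0,\dots,n-1\}$ such that $\omega$ has exactly $M+1$ points in the window $(k\eta,(k+1)\eta]$, with marks $a_0,\dots,a_M$ and times $\eta(k+s_j)$, where $|s_j-t_j|<\rho$. On these windows $I$ follows the pattern. Under $\P^{x,a}$, conditionally on the past, each window belongs to $\W$ with probability at least $\varpi(\Lambda\eta)$, where
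\[
\varpi(s)=(2\rho s\nu_-)^{M+1}e^{-s|A|\nu_+}.
\]
Hence
\begin{equation}\label{miss}
\P^{x,a}(\W=\emptyset)\le(1-\varpi(\Lambda\eta))^n .
\end{equation}

Collect the times with indices $1\le j\le M$ of all the windows in $\W$ into a vector $\tau\in\R^q$, $q=M|\W|$. It belongs to an open cube $Q$ of side $2\rho\eta$, determined by $\W$. Under $\P$, given $\W$ and all the other coordinates of $\omega$, the vector $\tau$ is uniformly distributed on $Q$.

Let $Q'$ be the concentric cube of twice the side. If $\tau+v\in Q'$, let $\omega^v$ be the configuration in which $\tau$ is replaced by $\tau+v$. Each displaced point stays in its own subinterval of its window, so the order of the points is unchanged. If $\tau_i$ is a jump from $a_{j-1}$ to $a_j$, write $G_i=G_{(a_{j-1},a_j)}$. Along the trajectory $X$ we define
\[
J=J_{0,T},\qquad S:\R^q\to E,\qquad Sv=\sum_{i=1}^qv_i\,J_{\tau_i,T}\,G_i(X_{\tau_i}),
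\]
with $S=0$ if $\W=\emptyset$. The components of $S^*\psi$ are the numbers $\langle p(\tau_i),G_i(X_{\tau_i})\rangle$, which appear in \eqref{obs}.

\begin{lemma}\label{L:shift}
Let $x,y\in K$, $\tau+v\in Q'$ and $\delta=\|y-x\|+|v|$. Denote by a prime the objects built from $(y,a,\omega^v)$ in place of $(x,a,\omega)$, with the same displaced points. Let $\mathcal N$ be the number of points of $\omega$ in $(0,T]$. Then $I'_T=I_T$, and there is $C$, independent of $x,y,a,\omega,v$, such that
\begin{itemize}
\item[(i)] $\|X'_T-X_T-J(y-x)-Sv\|\le C\delta^2$;
\item[(ii)] $\|J\|+\|S\|\le C$ and $\|J'-J\|+\|S'-S\|\le C\delta$;
\item[(iii)] $Z_T+Z'_T\le C^{1+\mathcal N}$ and $|Z'_T-Z_T|\le C^{1+\mathcal N}\delta$. If $v=0$, the same bounds hold at every time $t\le T$.
\end{itemize}
\end{lemma}
\noindent The proof is given in Section \ref{P:shift}.

\begin{proposition}\label{P:contr}
There is $\Lambda_0\ge0$, depending only on $L$, $b$, $K$, $\nu_\pm$, and equal to $0$ under \hyp{gap}, with the following property. For every $\Lambda>\Lambda_0$ one can choose the pattern, $\eta$, $n$, $T$, and constants $\gamma\in(0,1]$ and $\varepsilon,C_*>0$, such that for all $(x,a)\in K\times A$
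\begin{align}
&\|J^*\psi\|^2\le C_*|S^*\psi|^2+\varepsilon^2\|\psi\|^2\quad\text{for all }\psi\in E,\text{ whenever }\W\ne\emptyset,\label{dual}\\
&\varepsilon^\gamma+e^{\gamma c_0T}\,\P^{x,a}(\W=\emptyset)\le\tfrac14 .\label{small}
\end{align}
\end{proposition}
\noindent The proof is given in Section \ref{P:contrproof}.

\section{Invariant measures and exponential mixing}\label{S:main}

From now on $\Lambda_0$, $\gamma$ and $T$ are those of Proposition \ref{P:contr}. For $f:K\times A\to\R$ set
\[
[f]_\gamma=\sup_{a\in A}\ \sup_{x\ne y}\frac{|f(x,a)-f(y,a)|}{\|x-y\|^\gamma}.
\]
The first step is an inequality of Doeblin--Fortet type.

\begin{theorem}\label{T:DF}
Let $\Lambda>\Lambda_0$. There are $C,\delta_0>0$ such that:
\begin{itemize}
\item[(i)] $[P_Tf]_\gamma\le\frac12[f]_\gamma+C\|f\|_\infty$ whenever $[f]_\gamma<\infty$;
\item[(ii)] for all $x,y\in K$ with $\|x-y\|\le\delta_0$ there are controls $\alpha,\alpha'$ with
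$\|\phi^\alpha(T,x)-\phi^{\alpha'}(T,y)\|\le\frac12\|x-y\|$.
\end{itemize}
\end{theorem}
\noindent The proof is given in Section \ref{P:DF}. We can now state our main result.

\begin{theorem}\label{T:main}
Assume \hyp{L}, \hyp{b}, \hyp{Lie} and \hyp{$\nu$}. Let $\Lambda>\Lambda_0$; under \hyp{gap} this means any $\Lambda>0$. Then $(P_t)$ has finitely many ergodic invariant probability measures on $K\times A$, and their supports are disjoint. Moreover, the following statements are equivalent.
\begin{itemize}
\item[(a)] There is a unique invariant probability measure.
\item[(b)] There is an accessible point.
\item[(c)] There are a probability measure $\pi$ and constants $C,\mu>0$ such that, for all $f$ with $[f]_\gamma<\infty$,
\[
\sup_{K\times A}|P_tf-\pi(f)|\le Ce^{-\mu t}\big(\|f\|_\infty+[f]_\gamma\big),\qquad t\ge0 .
\]
\end{itemize}
\end{theorem}
\noindent The proof is given in Section \ref{P:main}.

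\begin{remark}
Statement (b) does not involve the rates. Thus, under \hyp{gap}, exponential mixing is a property of the control system alone: it holds for one choice of $(\Lambda,\nu)$ if and only if it holds for all of them. Hypothesis \hyp{gap} is used only through \eqref{cone}.
\end{remark}

\section{Application to the Navier--Stokes equations}\label{S:NS}

Let $H$ be the space of square integrable, divergence-free vector fields with zero mean on the torus $\R^d/2\pi\mathbb Z^d$. We denote by $|\cdot|_k$ the homogeneous Sobolev norms. For a viscosity $\kappa>0$ we consider
\begin{equation}\label{NS}
\partial_tu+\kappa(-\Delta)^\sigma u+\tfrac12B(u,u)=h_{I_t},
\end{equation}
where $B(u,u')$ is the Leray projection of $(u\cdot\nabla)u'+(u'\cdot\nabla)u$. We assume that either $d=2$ and $\sigma\ge1$, or $d=3$ and $\sigma>3/2$. In these cases \eqref{NS} is well posed in $H$, see \cite{Li}. The forces $h_a\in H$, $a\in A$, are smooth, and $I$ is a Markov chain with jump rates $\Lambda\nu(a,c)>0$.

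We call the family $(h_a)$ \emph{saturating} if the smallest vector space that contains all the differences $h_a-h_{a'}$ and is stable under $B$ contains all the trigonometric polynomials in $H$. The following example is a special case of the criterion in \cite{HM}. For $d=3$ see \cite{Ro}.

\begin{lemma}\label{L:five}
Let $d=2$. The family made of $h_0=0$ and of the four fields whose vorticities are arbitrary nonzero multiples of $\cos x_1$, $\sin x_1$, $\cos(x_1+x_2)$, $\sin(x_1+x_2)$ is saturating.
\end{lemma}
\begin{proof}
Complexify the generated space, and call $k\in\mathbb Z^2\setminus\{0\}$ reached if the space contains the fields with vorticities $e^{\pm ik\cdot x}$. For vorticities $e^{ik\cdot x}$ and $e^{il\cdot x}$, the vorticity of $B$ is
\[
\pm(k^\perp\cdot l)\big(|k|^{-2}-|l|^{-2}\big)e^{i(k+l)\cdot x}.
\]
So $k\pm l$ are reached whenever $k$ and $l$ are reached, not parallel, and of different lengths. From $(1,0)$ and $(1,1)$ we reach successively $(0,1)$, $(2,1)$, $(2,0)$ and $(1,-1)$. Starting from $(\pm1,\pm1)$ and adding unit vectors, we reach every point off the axes. One more step reaches the points on the axes.
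\end{proof}

\begin{theorem}\label{T:NS}
Let $\kappa>0$ be arbitrary and let $(h_a)$ be saturating. There is $\Lambda_0\ge0$, which equals $0$ if $\sigma\ge3/2$, such that for every $\Lambda>\Lambda_0$ the process $(u_t,I_t)$ has finitely many ergodic stationary measures on $H\times A$. If $h_a=0$ for some $a$, it has a unique stationary measure $\pi$, and there are $C,\mu>0$ such that
\[
|P_tf(u_0,a)-\pi(f)|\le C(1+|u_0|_0)^Ce^{-\mu t}\big(\|f\|_\infty+\mathrm{Lip}(f)\big)
\]
for all bounded Lipschitz functions $f$ on $H\times A$, all $(u_0,a)$ and all $t\ge0$.
\end{theorem}

\begin{proof}
\emph{Step 1. The functional setting.} Let $E$ be the subspace of $H$ with norm $|\cdot|_2$. Set $L=\kappa(-\Delta)^\sigma$ and $b_a(u)=h_a-\frac12B(u,u)$. Sobolev spaces of order at least two are algebras, so \hyp{L} and \hyp{b}-(i) hold with $\theta=1/(2\sigma)$.

\emph{Step 2. The invariant set.} For any control we have $\frac d{dt}|u|_0^2+\kappa|u|_\sigma^2\le C$. Hence some ball $\mathcal B\subset H$ is invariant, and it is entered before time $C\log(2+|u_0|_0)$. If $d=2$, the vorticity equation also gives $\frac d{dt}|u|_1^2+\kappa|u|_{1+\sigma}^2\le C$. In both dimensions, Sobolev's embedding shows that solutions starting in $\mathcal B$ satisfy $\int_t^{t+1}\|u\|_{L^\infty}^2\,ds\le C$ for $t\ge1/2$.

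The inequality $|u\otimes u|_k\le C_k\|u\|_{L^\infty}|u|_k$ yields
\[
\tfrac d{dt}|u|_k^2+\kappa|u|_{k+1}^2\le C_k\big(1+\|u\|_{L^\infty}^2|u|_k^2\big),\qquad k\ge1 .
\]
Apply the uniform Gronwall lemma \cite[Chapter III, Lemma 1.1]{Te} on intervals of length $2^{-k-1}$. By induction on $k$, the norm $|u(t)|_k$ is bounded for $t\ge1-2^{-k-1}$, uniformly in $u_0\in\mathcal B$ and in the control. Let $K$ be the closure of the set of all these values $u(t)$ with $t\ge1$. It satisfies \hyp{b}-(ii). Every solution lies in $K$ after time $t_0=1+C\log(2+|u_0|_0)$, so every stationary measure is carried by $K\times A$.

\emph{Step 3. The brackets.} The span $\mathcal L$ of the fields $G_w$ is stable under bracketing with each $F_c$. By the Jacobi identity it is a Lie algebra. It contains the constant fields $h_a-h_{a'}$. If $g,g'\in\mathcal L$ are constant, then $[g,[g',F_a]]=-B(g,g')$ is a constant field in $\mathcal L$. Saturation therefore gives \hyp{Lie}.

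\emph{Step 4. The gaps.} Consecutive distinct eigenvalues of $L$ are $\kappa m^\sigma<\kappa(m')^\sigma$, where $m<m'\le4m$ are consecutive sums of $d$ squares. The quotient in \hyp{gap} is at least $C^{-1}(m'-m)m^{\sigma-3/2}$. This is unbounded if $\sigma>3/2$. It is also unbounded if $\sigma=3/2$ and $d=2$, since sums of two squares have density zero.

\emph{Step 5. Conclusion.} Theorem \ref{T:main} gives the first assertion. If $h_a=0$, the constant control $a$ drives every point of $K$ to $0$ in $H$, hence in $E$. So $0$ is accessible, and (c) holds. The estimate follows from the Markov property at time $t_0$, and it is trivial for $t<t_0$.
\end{proof}

\section{Proofs of the results in Section \ref{S:control}}\label{S:proofs1}

Let $\beta$ be a bound for the norm of $Db_a(x):E\to E_{-\theta}$, for $a\in A$ and $x$ in a ball of $E$ containing $K$.

\subsection{Proof of Lemma \ref{L:lin}}\label{P:lin}

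Consider an equation $\dot z=-Lz+\bar\Gamma(t)z+g(t)$, where $\bar\Gamma(t):E\to E_{-\theta}$ has norm at most $\beta$. Since $\theta\le1/2$, we have $\langle\bar\Gamma z,z\rangle\le\|z\|_{1/2}^2+c_0\|z\|^2$, with $c_0>0$ depending only on $\beta$, $\theta$ and $\lambda_1$. Hence
\begin{equation}\label{energy}
\|z(t)\|\le e^{c_0(t-s)}\Big(\|z(s)\|+\int_s^t\|g(r)\|\,dr\Big).
\end{equation}
This gives the first bound in (i). The second follows from $\|e^{-tL}z\|\le t^{-1/2}\|z\|_{-1/2}$, Duhamel's formula, and Gronwall's lemma with a singular kernel \cite[Section 7.1]{He}.

For (ii), let $y(t)=\phi^{\alpha'}(t,y)$ and $z(t)=y(t)-x(t)$. Apply \eqref{energy} with
\[
\bar\Gamma(t)=\int_0^1Db_{\alpha(t)}(x(t)+rz(t))\,dr,\qquad g(t)=(b_{\alpha'(t)}-b_{\alpha(t)})(y(t)).
\]

For (iii), the function $z(t)=G_w(x(t))$ is piecewise $C^1$ in $E_1$ and solves $\dot z=-Lz+\Gamma(t)z+G_{w\alpha(t)}(x(t))$. Therefore
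\[
z(T)=J_{t,T}z(t)+\int_t^TJ_{s,T}G_{w\alpha(s)}(x(s))\,ds,
\]
which is the claim. \qed

\subsection{Proof of Proposition \ref{P:obs}}\label{P:obsproof}

\emph{Step 1. Finitely many brackets suffice.} There are $r$ and $C_1$ such that
\begin{equation}\label{step1}
\|\Pi_Np\|\le\tfrac14\|p\|+C_1\max_{|w|\le r}|\langle p,G_w(x)\rangle|,\qquad p\in E,\ x\in K .
\end{equation}
Otherwise, for each $r$ there are $x_r\in K$ and a unit vector $p_r$ with $\|\Pi_Np_r\|>1/4$ and $|\langle p_r,G_w(x_r)\rangle|\le1/r$ for $|w|\le r$. Along a subsequence, $x_r\to x$ and $p_r\rightharpoonup p$. Then $\|\Pi_Np\|\ge1/4$ and $p$ is orthogonal to all the $G_w(x)$. This contradicts \hyp{Lie}.

\emph{Step 2. A finite-dimensional problem.} For a control $\alpha$ on $[0,1]$, consider Lipschitz functions $m=(m_w)_{|w|\le r}$ such that
\begin{equation}\label{nilp}
\dot m_w(s)=m_{w\alpha(s)}(s)\quad\text{if }|w|<r,\qquad\dot m_w(s)=g_w(s)\quad\text{if }|w|=r .
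\end{equation}
We claim that there are a pattern and a constant $C_2$ such that, if $\alpha$ follows the pattern on $[0,1]$ with times $s_j$, then every such $m$ satisfies
\begin{equation}\label{step2}
\|m\|_\infty\le C_2\Big(\sum_{j=1}^M|m_{(a_{j-1},a_j)}(s_j)|+\|g\|_\infty\Big).
\end{equation}

Fix a Borel map $\alpha^*:[0,1]\to A$ that takes each value on a set of positive measure in every subinterval. For $k\ge1$, choose a step function that agrees with $\alpha^*$ outside a set of measure $1/k$. Modify it on a set of measure at most $1/k$, so that each interval $(i/k,(i+1)/k)$ contains a jump from $a$ to $a'$ for every pair $a\ne a'$. Let $t_1<\dots<t_M$ be its jump times and $a_0,\dots,a_M$ its values, and choose $0<t_0<\min(t_1,1/k)$. If $\rho$ is small, every control following this pattern has such jumps in the same intervals, and it agrees with $\alpha^*$ outside a set of measure $4/k$.

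Suppose the claim is false. Then for each $k$ there are a control $\alpha^k$ following the $k$-th pattern and a solution $m^k$ with $\|m^k\|_\infty=1$, for which the bracket in \eqref{step2} is at most $1/k$. The functions $m^k$ are uniformly Lipschitz, so a subsequence converges uniformly to some $m\ne0$. The jumps of each type become dense, and therefore $m_w\equiv0$ for $|w|=0$. Since $\alpha^k\to\alpha^*$ in measure, we have $\dot m_w=m_{w\alpha^*(s)}$ almost everywhere for $|w|<r$.

If $m_w\equiv0$ and $|w|<r$, then $m_{wc}$ vanishes almost everywhere on $\{\alpha^*=c\}$, hence on a dense set, hence everywhere. By induction $m=0$, a contradiction.

\emph{Step 3. Scaling.} Let $\alpha$ follow the pattern of Step 2 on $[t,t+\eta]$, with $\eta\le1$. Set
\[
m_w(s)=\eta^{|w|}\,\langle p(t+\eta s),G_w(x(t+\eta s))\rangle,\qquad s\in[0,1].
\]
By Lemma \ref{L:lin}-(iii), $m$ solves \eqref{nilp} for the rescaled control. By Lemma \ref{L:lin}-(i), $\|p\|\le e^{c_0}\|p(t+\eta)\|$ on $[t,t+\eta]$. Hence $\|g\|_\infty\le C_3\eta^{r+1}\|p(t+\eta)\|$, where
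\[
C_3=e^{c_0}\max_{|w|=r+1}\sup_K\|G_w\|.
\]
Denote by $\Sigma$ the sum in \eqref{obs}. Then \eqref{step2} gives
\[
\max_{|w|\le r}|\langle p(t+\eta),G_w(x(t+\eta))\rangle|\le C_2\big(\eta^{-r}\Sigma+C_3\eta\|p(t+\eta)\|\big).
\]
We insert this into \eqref{step1} and choose $\eta_0\le1$ with $C_1C_2C_3\eta_0\le1/4$. \qed

\subsection{Proof of Lemma \ref{L:gap}}\label{P:gap}

Choose $N$ such that $\lambda_{N+1}>\lambda_N$ and $\lambda_{N+1}-\lambda_N\ge4\beta\ell^\theta$, where $\ell=(\lambda_N+\lambda_{N+1})/2$. The gap is at most $2\ell$, so $\beta\ell^{\theta-1}\le1/2$. The adjoint state solves $-\dot p=-Lp+\Gamma^*p$ in the variational sense, and $\|\Gamma^*p\|\le\beta\|p\|_\theta$. Let $p_k$ be its coordinates in the eigenbasis, and set
\[
V=\|(1-\Pi_N)p\|^2-\|\Pi_Np\|^2 .
\]
Since $\|(1-2\Pi_N)p\|=\|p\|$, we obtain
\begin{align*}
-\tfrac12\dot V+\ell V&\le-\sum_k|\lambda_k-\ell|\,p_k^2+\beta\|p\|_\theta\|p\|\\
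&\le-\sum_k\Big(|\lambda_k-\ell|-\tfrac\beta2\big(\ell^{-\theta}\lambda_k^{2\theta}+\ell^\theta\big)\Big)p_k^2 .
\end{align*}
Every coefficient in the last sum is nonnegative. Indeed, if $\lambda_k\le2\ell$, the subtracted term is at most $\frac32\beta\ell^\theta$, while $|\lambda_k-\ell|\ge2\beta\ell^\theta$. If $\lambda_k>2\ell$, it is at most $\beta\lambda_k\ell^{\theta-1}\le\lambda_k/2\le\lambda_k-\ell$.

It follows that $V(t)\le e^{-2\ell(T-t)}V(T)\le e^{-2\ell(T-t)}\|\psi\|^2$. As $\|p\|^2=2\|\Pi_Np\|^2+V$, we get \eqref{cone}. \qed

\section{Proofs of the results in Sections \ref{S:rand} and \ref{S:main}}\label{S:proofs2}

\subsection{Proof of Lemma \ref{L:shift}}\label{P:shift}

The controls $I$ and $I'$ differ only on the disjoint intervals with endpoints $\tau_i$ and $\tau_i+v_i$. These lie in $[0,T-1]$ and have total length at most $C\delta$. By Lemma \ref{L:lin}-(ii), $z=X'-X$ satisfies $\|z(t)\|\le C\delta$ on $[0,T]$.

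(i) We have
\[
\dot z=-Lz+\Gamma z+e+(b_{I'}-b_I)(X'),\qquad\|e\|_{-1/2}\le C\|z\|^2 .
\]
On the $i$-th interval the last term equals $\operatorname{sign}(v_i)\,G_i(X')$. Duhamel's formula and Lemma \ref{L:lin}-(i) give
\[
z(T)=J(y-x)+\sum_i\int_{\tau_i}^{\tau_i+v_i}J_{s,T}G_i(X'_s)\,ds+O(\delta^2).
\]
We have $\|G_i(X'_s)-G_i(X_s)\|_{-1/2}\le C\delta$, and $J_{s,T}:E_{-1/2}\to E$ is uniformly bounded for $s\le T-1$. Moreover $s\mapsto J_{s,T}G_i(X_s)$ is uniformly Lipschitz by Lemma \ref{L:lin}-(iii). Thus, on the $i$-th interval,
\begin{equation}\label{needle}
\|J_{s,T}G_i(X'_s)-J_{\tau_i,T}G_i(X_{\tau_i})\|\le C\delta,
\end{equation}
and (i) follows.

(ii) The first bound is clear, since $q\le Mn$. For the second, write
\[
J'_{s,T}-J_{s,T}=\int_s^TJ'_{t,T}\big(\Gamma'(t)-\Gamma(t)\big)J_{s,t}\,dt .
\]
The norm of $\Gamma'-\Gamma:E\to E_{-1/2}$ is at most $C\delta$ where $I=I'$. It is at most $C$ on the remaining set, which has measure at most $C\delta$ and lies in $[0,T-1]$. Hence $\|J'_{s,T}-J_{s,T}\|\le C\delta$ for all $s$. Together with \eqref{needle} at $s=\tau_i+v_i$, this gives the bound on $S'-S$.

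(iii) The first bound follows from \eqref{Z}. The two configurations have the same sequence of marks, and the states at corresponding jump times differ by at most $C\delta$. By \hyp{$\nu$}, $|\log Z'_T-\log Z_T|\le C(1+\mathcal N)\delta$, which implies the second bound. If $v=0$, the same argument applies at any $t\le T$. \qed

\subsection{Proof of Proposition \ref{P:contr}}\label{P:contrproof}

Given $N$, take the pattern and $\eta_0$ of Proposition \ref{P:obs}, and let $\eta\le\eta_0$. If $\W\ne\emptyset$, let $t\le n\eta$ be the right endpoint of a window in $\W$. Then
\begin{equation}\label{window}
\|\Pi_Np(t)\|\le\tfrac12\|p(t)\|+\sqrt M\,C_\eta|S^*\psi|,\qquad\|J^*\psi\|\le e^{c_0t}\|p(t)\| .
\end{equation}

\emph{The general case.} Take $T=2$ and $\gamma=1$. By the dual form of Lemma \ref{L:lin}-(i), $\|p(t)\|_{1/2}\le C_T\|\psi\|$ for $t\le1$. Hence
\[
\|(1-\Pi_N)p(t)\|\le C_T\lambda_{N+1}^{-1/2}\|\psi\| .
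\]
Choose $N$ so that $2e^{c_0}C_T\lambda_{N+1}^{-1/2}\le1/12$. This fixes the pattern and $\eta_0$, independently of $\Lambda$. For $\Lambda\ge1/\eta_0$ take $\eta=1/\Lambda$ and $n=\lfloor\Lambda\rfloor$. Then \eqref{window} gives
\[
\|J^*\psi\|\le C|S^*\psi|+\tfrac1{12}\|\psi\|,
\]
so \eqref{dual} holds with $\varepsilon=1/8$. By \eqref{miss}, inequality \eqref{small} holds as soon as $e^{2c_0}(1-\varpi(1))^{\lfloor\Lambda\rfloor}\le1/8$. This determines $\Lambda_0$.

\emph{The case of} \hyp{gap}. Let $\Lambda>0$ be arbitrary. Take $N$ and $\ell$ from Lemma \ref{L:gap}, and set $\eta=\eta_0$. Since $1-\sqrt2/2>1/4$, inequalities \eqref{cone} and \eqref{window} give
\[
\|p(t)\|\le C|S^*\psi|+4e^{-\ell(T-t)}\|\psi\| .
\]
For $n\ge1/\eta$ take $T=(2+c_0/\ell)\,n\eta$. Then $c_0t-\ell(T-t)\le-\ell n\eta$, so \eqref{dual} holds with $\varepsilon=6e^{-\ell n\eta}$. Choose $\gamma\in(0,1]$, independent of $n$, so small that
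\[
e^{\gamma c_0(2+c_0/\ell)\eta}\big(1-\varpi(\Lambda\eta)\big)<1 .
\]
By \eqref{miss}, both terms on the left of \eqref{small} tend to $0$ as $n\to\infty$, uniformly in $(x,a)$. It remains to fix $n$ large. \qed

\subsection{Proof of Theorem \ref{T:DF}}\label{P:DF}

Fix the parameters of Proposition \ref{P:contr}. The constants below may depend on them. Let $a\in A$ and $x,y\in K$, with $\delta=\|y-x\|\in(0,\delta_0]$, where $\delta_0\le1$ will be chosen small. Set $\xi=(y-x)/\delta$.

\emph{Step 1. The displacement.} Let $\zeta=\varepsilon^2/C_*$. Along the trajectory starting from $(x,a)$, define
\[
\psi=(SS^*+\zeta)^{-1}J\xi,\qquad\bar v=-S^*\psi .
\]
Then $J\xi+S\bar v=\zeta\psi$, and in all cases $\|\zeta\psi\|\le\|J\xi\|\le e^{c_0T}$. If $\W\ne\emptyset$, then \eqref{dual} gives
\[
|S^*\psi|^2+\zeta\|\psi\|^2=\langle\xi,J^*\psi\rangle\le\sqrt{C_*}\,\big(|S^*\psi|^2+\zeta\|\psi\|^2\big)^{1/2}.
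\]
Therefore $\zeta\|\psi\|^2\le C_*$, that is, $\|\zeta\psi\|\le\varepsilon$.

By Lemma \ref{L:shift}-(ii), $\bar v$ is bounded and Lipschitz continuous as a function of $\tau\in Q$, uniformly in $x$, $\xi$ and the other coordinates of $\omega$. For $\delta_0$ small we can thus define $\Psi(\omega)=\omega^{\delta\bar v(\omega)}$. Let primes refer to $(y,a,\Psi(\omega))$. By Lemma \ref{L:shift}-(i),
\begin{equation}\label{dist}
\|X'_T-X_T\|\le\delta\big(\varepsilon\,\mathbf 1_{\{\W\ne\emptyset\}}+e^{c_0T}\mathbf 1_{\{\W=\emptyset\}}+C\delta\big).
\end{equation}
Since $\varepsilon\le1/4$ by \eqref{small}, any $\omega$ with $\W\ne\emptyset$ provides the controls required in (ii), if $\delta_0$ is small.

\emph{Step 2. The cost of the displacement.} Condition on $\W\neq\emptyset$ and on all the coordinates of $\omega$ other than $\tau$. Then $\mathcal N$ is fixed, $\tau$ is uniform on $Q$, and $\Psi$ acts as the map $\tau\mapsto\tau+\delta\bar v(\tau)$. For small $\delta_0$ this map is bi-Lipschitz, with Jacobian $1+O(\delta)$. Its image lies in the $C\delta$-neighborhood of $Q$ and has volume at least $(1-C\delta)|Q|$. So the symmetric difference between the image and $Q$ has volume at most $C\delta|Q|$. By the change of variables formula, for every bounded Borel function $\Phi$ on $Q'$,
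\[
\frac1{|Q|}\Big|\int_Q\Phi(\tau+\delta\bar v(\tau))\,d\tau-\int_Q\Phi(\tau)\,d\tau\Big|\le C\delta\sup|\Phi| .
\]
We apply this to the function $Z_Tf(X_T,I_T)$ built from the initial point $(y,a)$, which is bounded by $C^{1+\mathcal N}\|f\|_\infty$. On $\{\W=\emptyset\}$ the map $\Psi$ is the identity. Since $\mathcal N$ has all exponential moments under $\P$, we obtain
\begin{equation}\label{cost}
\big|P_Tf(y,a)-\E[Z'_Tf(X'_T,I'_T)]\big|\le C\delta\|f\|_\infty .
\end{equation}

\emph{Step 3. Conclusion.} Recall that $I'_T=I_T$. By \eqref{cost} and Lemma \ref{L:shift}-(iii),
\[
|P_Tf(y,a)-P_Tf(x,a)|\le C\delta\|f\|_\infty+[f]_\gamma\,\E\big[Z_T\|X'_T-X_T\|^\gamma\big].
\]
The last term is an expectation under $\P^{x,a}$. By \eqref{dist} and \eqref{small} it is at most $\delta^\gamma(1/4+(C\delta)^\gamma)$, hence at most $\delta^\gamma/2$ for $\delta_0$ small. For pairs with $\|x-y\|>\delta_0$ we use the bound $2\delta_0^{-\gamma}\|x-y\|^\gamma\|f\|_\infty$. This proves (i). \qed

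\subsection{Proof of Theorem \ref{T:main}}\label{P:main}

Lemma \ref{L:lin}-(ii) and Lemma \ref{L:shift}-(iii) with $v=0$ give $[P_tf]_\gamma\le C([f]_\gamma+\|f\|_\infty)$ for $t\le T$. In particular $(P_t)$ is Feller. By the Krylov--Bogolyubov argument, every nonempty compact invariant set carries an invariant probability measure. Iterating Theorem \ref{T:DF}-(i), we get
\begin{equation}\label{iter}
[P_tf]_\gamma\le C2^{-t/T}[f]_\gamma+C\|f\|_\infty,\qquad t\ge0 .
\end{equation}

\emph{Step 1. Ergodic measures.} Let $\pi\ne\pi'$ be ergodic, and let $[f]_\gamma<\infty$. The means $t^{-1}\int_0^tP_sf\,ds$ converge to $\pi(f)$ in $L^2(\pi)$. They are equicontinuous by \eqref{iter}, so they converge at every point of the support of $\pi$. The same holds for $\pi'$. If $(x,a)$ and $(x',a)$ lie in the two supports, then \eqref{iter} yields
\[
|\pi(f)-\pi'(f)|\le C\|f\|_\infty\|x-x'\|^\gamma .
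\]
The two measures are mutually singular, so taking the supremum over $\|f\|_\infty\le1$ gives $2\le C\|x-x'\|^\gamma$. Thus the supports are uniformly separated. By compactness there are finitely many of them.

\emph{Step 2. The implications (c)$\Rightarrow$(a)$\Rightarrow$(b).} The first is immediate. Assume (a). Each set $R(x)\times A$ is compact and invariant, so it carries the unique invariant measure. Hence the first component of any point in the support of that measure is accessible.

In the remaining steps we assume (b) and prove (c).

\emph{Step 3. Two points can be brought together at a common time.} Fix $x,y\in K$. Let $\mathcal T$ be the set of $s\in\R$ for which there are controls $\alpha,\alpha'$ and a time $t\ge\max(0,-s)$ such that
\[
\|\phi^\alpha(t,x)-\phi^{\alpha'}(t+s,y)\|<\delta_0 .
\]
It is nonempty by (b). Let $s\in\mathcal T$. By Theorem \ref{T:DF}-(ii), the two controls can be continued so that the distance is less than $2^{-k}\delta_0$ when $t$ is replaced by $t+kT$. If $V>0$ bounds the speed of trajectories in $K$, it follows that $\mathcal T$ contains every $s'$ with $|s'-s|\le\delta_0/(2V)$. Therefore $\mathcal T=\R$, and in particular $0\in\mathcal T$.

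The controls and the time $t$ obtained for $s=0$ also work for all pairs near $(x,y)$. By compactness, $t$ can be taken bounded uniformly on $K\times K$. After time $t$ we halve the distance repeatedly, and we use a common control on a last interval of length less than $T$. We conclude that for every $\delta>0$ there is an integer $k\ge1$ such that any two points of $K$ can be steered, at time $kT$, to within distance less than $\delta$ of each other.

\emph{Step 4. A uniform lower bound.} Consider two independent copies $(X,I)$ and $(\tilde X,\tilde I)$ of the PDMP, with arbitrary initial states. We claim that the event
\[
D=\{\|X_{kT}-\tilde X_{kT}\|<\delta,\ I_{kT}=\tilde I_{kT}\}
\]
has positive probability. Given one of the controls $\alpha$ of Step 3, consider the configurations whose points in $(0,kT]$ are the following: one near time $0$ with mark $\alpha(0)$, one near each jump of $\alpha$ with the corresponding mark, and one just before $kT$ with a fixed mark. They have positive measure under $\P$, and hence under the law of the PDMP, since $Z>0$. For them, $I$ differs from $\alpha$ on a set of small measure. The claim follows from Lemma \ref{L:lin}-(ii).

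By the Feller property, the probability of $D$ is lower semicontinuous in the two initial states. So it is bounded below by some $p_0>0$. Writing $\osc f=\sup f-\inf f$, we obtain
\begin{equation}\label{oscill}
\osc P_{kT}f\le(1-p_0)\osc f+p_0\,\delta^\gamma[f]_\gamma .
\end{equation}

\emph{Step 5. Contraction.} Theorem \ref{T:DF}-(i), iterated and applied to $f$ minus a constant, gives
\[
[P_{kT}f]_\gamma\le\tfrac12[f]_\gamma+C_1\osc f
\]
with $C_1$ independent of $k\ge1$. Choose $\delta$ such that $4C_1\delta^\gamma\le1/2$, and take the corresponding $k$ and $p_0$. Set
\[
\|f\|_*=\max\Big\{\osc f,\ \frac{[f]_\gamma}{4C_1}\Big\}.
\]
The last inequality and \eqref{oscill} show that
\[
\|P_{kT}f\|_*\le\max\{3/4,\ 1-p_0/2\}\,\|f\|_* .
\]
Since $\osc P_tf$ is nonincreasing in $t$, it follows that $\osc P_tf\le Ce^{-\mu t}\|f\|_*$ for some $\mu>0$. Finally, if $\pi$ is an invariant probability measure, then $|P_tf-\pi(f)|\le\osc P_tf$. This proves (c). \qed

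\end{document}
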